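\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\wh}[1]{\widehat{#1}}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\cS}{\mathcal S}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Oh}{\mathcal O}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\per}{per}
\renewcommand{\phi}{\varphi}

\begin{document}
\title{Polynomial size SLPs for solutions of equations in free, hyperbolic and toral relatively hyperbolic groups}
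\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a free, a torsion-free hyperbolic or a toral relatively hyperbolic group. Diekert, Kharlampovich and Mohajeri Moghaddam showed that if a system of equations of size $n$ over $G$ has a solution of length $N$, then some solution is given by a straight-line program (SLP) of size polynomial in $n+\log N$. We remove the dependence on $N$: every satisfiable Boolean formula of equations over $G$ has a solution given by an SLP of size polynomial in $n$. Hence shortest solutions have single-exponential length, and the existential theory of $G$ is NP-complete if $G\neq 1$. This completes, for groups, the program stated by these authors. Even for equations in a free group the best known upper bound was polynomial space. The proof cuts a solution into linearly many ranges of scales, each of which is governed by a linear system or by quadratic equations.
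\end{abstract}

\section*{Introduction}
It has long been conjectured that solvability of equations in free groups and free semigroups is NP-complete. Plandowski and Rytter \cite{PR} found that a minimal solution of length $N$ of a word equation of size $n$ can be compressed to size polynomial in $n+\log N$. Diekert, Kharlampovich and Mohajeri Moghaddam \cite{DKM} proved bounds of this form for free products of abelian groups, for Boolean formulae over torsion-free hyperbolic groups \cite[Cor.~5.5]{DKM}, and for systems of equations over toral relatively hyperbolic groups \cite[Thm.~6.3]{DKM}. Their declared aim was NP-completeness of the existential theories of these groups. What remained to be shown is that $\log N$ can be taken polynomial in $n$.

To our knowledge the best general upper bounds are space bounds. For free groups the problem is in PSPACE \cite{Gut,DGH}, and Je\.z's recompression \cite{Jez} leads to NSPACE$(n\log n)$ \cite{CDE}. For torsion-free hyperbolic groups Ciobanu and Elder \cite{CE} obtained NSPACE$(n^2\log n)$. These methods give double-exponential bounds on $N$. Membership in NP was known for quadratic equations \cite{KLMT,LM,KMTV}.

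In this paper we prove the conjecture for all these groups. For a fixed toral relatively hyperbolic group, every satisfiable Boolean formula of equations has a solution with an SLP of polynomial size (Theorem~\ref{thm:main}), and the existential theory is NP-complete (Corollary~\ref{cor:np}). The conjecture for free semigroups is not settled here, see Remark~\ref{rem:open}.

The central argument is in Section~\ref{sec:word}. With a solution we associate one graph for each scale. These are variants of Rauzy graphs in which two factors are identified only if the equations force them to be equal. An Euler characteristic count shows that the map from one graph to the next is a homotopy equivalence, with $\Oh(n)$ exceptions. The count is Cassaigne's formula for bispecial factors \cite{Cas}, and the role of extension graphs which are trees is familiar from \cite{BDD}. The new point is that for forced identifications almost all extension graphs are connected. Each exception is described by a linear system. Each range of scales between two exceptions, however long, is described by a quadratic system of polynomial size (Section~\ref{sec:graph}).

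In order to preserve inequalities we solve these systems generically, in iterated extensions of centralizers (Sections~\ref{sec:pre} and~\ref{sec:quad}). This is a quantitative form of a method of Kharlampovich and Myasnikov \cite{KM}, see also \cite{Sela,CG}. In the last two sections we pass to relatively hyperbolic groups by canonical representatives, as in \cite{DKM}, and we show that the generators of the extensions can be replaced by powers with polynomially bounded exponents.

\section{Preliminaries}\label{sec:pre}
\subsection{Words and equations}
Alphabets $A$ and sets of variables carry an involution $a\mapsto\ov a$ without fixed points. It extends to $A^*$ by $\ov{uv}=\ov v\,\ov u$, and $F(A)$ is the free group in which $\ov a=a^{-1}$. A nonempty reduced word $w$ is different from $\ov w$. In groups we write $g^h=h^{-1}gh$ and $[g,h]=g^{-1}g^h$. The \emph{size} of a system or formula is its number of symbols, including the list of its variables. By $\poly(n)$ we denote a polynomial bound. It is absolute in Sections~\ref{sec:pre}--\ref{sec:word} and may depend on the fixed group afterwards.

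We use two classical facts. A word with periods $p,q$ and length at least $p+q$ has period $\gcd(p,q)$ (Fine and Wilf). A solvable linear system over $\Z$ has a solution of polynomial binary size, and the kernel of an integer matrix has a basis of polynomial binary size \cite{Sch}.

\subsection{Extensions of centralizers}
A group is \emph{CSA} if its maximal abelian subgroups are malnormal. Throughout, $H$ denotes a torsion-free CSA group with a distinguished pair of non-commuting elements. Commutation is transitive on $H\setminus\{1\}$. For $c\ne1$ the centralizer $C=C_H(c)$ is maximal abelian, and an abelian subgroup which is not contained in $C$ meets $C$ trivially. Virtually abelian subgroups of $H$ are abelian. The group
\[H(c,t)=H*_C(C\times\gen t)\]
is again torsion-free and CSA \cite{MR}. In it, the centralizer of $c$ is $C\times\gen t$, and maximal abelian subgroups of $H$ which are not conjugate to $C$ remain maximal abelian. An \emph{extension} of $H$ is the result of finitely many such steps.

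\begin{lemma}\label{lem:britton}
Let $b\in H\setminus C$. The following assertions hold in $H(c,t)$.
\begin{enumerate}
\item If $A,B\le H$ meet $C$ trivially, then $\gen{A,B^t}=A*B^t$.
\item If $1\ne a\in H$, then $[a,b^t]\ne1$.
\item For $z=tbtbt$ we have $\gen{H,z}=H*\gen z$, and $z$ has infinite order.
\end{enumerate}
\end{lemma}
\begin{proof}
The first assertion follows from Britton's lemma. The second follows from the first if $a\notin C$, and otherwise $[a,b^t]=[a,b]^t\neq 1$. In a reduced word of $H*\gen z$ a pinch can occur only inside $z^{\pm1}hz^{\mp1}$ with $1\ne h\in C$. After its removal the next two letters $t^{\pm1}$ are separated by $b^{\pm1}hb^{\mp1}\notin C$. So the middle letter $t$ of each $z$ survives.
\end{proof}
We call an element $z$ as in the third assertion a \emph{free element}.

\subsection{Straight-line programs}
An \emph{SLP} is a list of instructions, each of which returns $1$, an input, the inverse of an earlier result, or the product of two earlier results. Its \emph{size} is the number of instructions. An \emph{extended SLP} (\emph{ESLP}) over $H$ has one more type of instruction: for an earlier result $c\neq1$, replace the current group $H'$ by $H'(c,t)$ and return $t$. The distinguished pair is always available as input. Thus a free element over the current group takes $\Oh(1)$ instructions.

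\begin{definition}
Let $g$ be a tuple in $H$ and $g'$ a tuple of the same length in an extension of $H$. Then $g'$ \emph{dominates} $g$ (over $H$) if $w(g')=1$ implies $w(g)=1$ for every word $w$ with coefficients in $H$.
\end{definition}
This holds if a retraction onto $H$ maps $g'$ to $g$. A tuple of successive free elements dominates every tuple. Domination is transitive along a tower of extensions, and it is preserved if we apply the same words with coefficients in $H$ to both tuples. In particular, the parts of a tuple can be dominated one after another.

\begin{definition}
Let $q$ be a solution of a system $\cS$ over $F(A)$. We say that $q$ has \emph{cost} at most $s$ if the following holds for every $H$ and every homomorphism $f:F(A)\to H$. Some ESLP of size at most $s$ with inputs in $f(A)$ computes a solution of $f(\cS)$ which dominates $f\circ q$.
\end{definition}
The program may depend on $f$ and $q$ in any way. We shall never have to find it.

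\begin{lemma}\label{lem:linear}
Write $C=C_H(c)$ additively. Let $D$ be an integer matrix of binary size $M$, and let $y,y^0\in C^d$ with $Dy=Dy^0$. Then an ESLP of size $\poly(M)$ with inputs $c,y^0$ computes a tuple $y'$ in the extended centralizer of $c$ which satisfies $Dy'=Dy$ and dominates $y$.
\end{lemma}
\begin{proof}
Let $b_1,\dots,b_r$ be a basis of polynomial size of the kernel of $D$ in $\Z^d$. Extend the centralizer of $c$ by $t_1,\dots,t_r$ and compute $y'=y^0+\sum b_it_i$ by repeated doubling. As $C$ is torsion-free, $y-y^0=\sum b_ic_i$ for some $c_i\in C$. The retraction $t_i\mapsto c_i$ maps $y'$ to $y$.
\end{proof}

The next lemma uses the well-known translation of exponents into linear systems, compare \cite{KP}.

\begin{lemma}\label{lem:powers}
Let $q$ be a solution of a system $\cS$ of size at most $M$ over a free group. Assume that each value of $q$ is a product of at most $M$ powers, with arbitrary exponents, of words of length at most $M$. Then $q$ has cost $\poly(M)$.
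\end{lemma}
\begin{proof}
Writing conjugators letter by letter, we may assume that each value is a product of polynomially many \emph{blocks}. A block is a single letter or a power of a \emph{base} $\beta$. The bases are cyclically reduced, are not proper powers, and distinct bases are not conjugate up to inversion.

Substitute $q$ in an equation $w=1$ and fix a non-crossing matching of the letters which describes a free reduction. No two letters of one block are matched. Hence the letters matched between two given blocks form a factor in each of them. Suppose that the blocks are powers of $\beta$ and $\beta'$ and that this factor has length at least $|\beta|+|\beta'|$. By Fine and Wilf, $\beta=\beta'$, and whole copies of $\beta$ are matched with whole copies of $\beta^{-1}$. We replace these two runs of whole copies by $y$ and $y^{-1}$, where $y$ is a new unknown. After all replacements the word is still freely trivial, and each power of $\beta$ has become a product of polynomially many $\beta^{\pm1}$ and $y^{\pm1}$.

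Introduce also an unknown for each power in $q$. For each of its copies in the equations, require that it equals the corresponding product. For each base $\beta$ this is a linear system of polynomial size. Solutions of these systems in abelian groups containing the elements $f(\beta)$ give a solution of $f(\cS)$. Each system has a solution in $\gen\beta$ coming from $q$, hence also one with exponents of polynomial binary size. We apply Lemma~\ref{lem:linear} for every $\beta$ with $f(\beta)\ne1$. For the other bases we set all unknowns to $1$.
\end{proof}

\section{Quadratic equations}\label{sec:quad}
\subsection{Standard equations}
A \emph{standard equation} over $H$ has the form $w_1\cdots w_m=1$. It is composed of \emph{boundary factors} $c^z$ with $1\ne c\in H$ and either of \emph{squares} $x^2$ or of \emph{handles}. A handle consists of two consecutive factors $x^{-1}$ and $x^y$. Different constituents use different variables $x,y,z$. A solution is \emph{abelian} if the values of all $x$, $y$ and $w_j$ commute.

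\begin{lemma}\label{lem:standard}
Let $g$ be a non-abelian solution of a standard equation. Assume that $m\ge4$ or that the equation is $x^{-1}x^yc^z=1$. Then an ESLP of size $\poly(m)$ computes, from $g$ and the coefficients, a solution which dominates every solution in $H$.
\end{lemma}
\begin{proof}
We change $g$ until it is injective on $\wh\Pi=\gen{H,\text{variables}\mid w_1\cdots w_m}$. In the first two steps we use the same name for an element and its current value.

\emph{Step 1: all factors become nontrivial.} If $x=1$ in a handle, give $x$ the value of $y$, or any nontrivial value if $y=1$. If some square is trivial, choose a trivial square $x^2$ whose cyclically next factor $w$ is nontrivial. The identity $x^2w=(xw)^2\,(w^{-1})^{xw}$ defines an invertible change of variables. It leads to a standard equation, possibly with one coefficient inverted, which has fewer trivial factors. These operations keep the solution non-abelian. In the end all $w_j$ are nontrivial. They do not all commute, since otherwise malnormality would put all $x$ and $y$ into their centralizer.

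\emph{Step 2: injectivity on vertex groups.} Define abelian subgroups $C_j\ni w_j$ of $\wh\Pi$ by $C_j=C_H(c)^z$ for a boundary factor, $C_j=\gen x$ for a square, and $C_j=\gen{w_j}$ in a handle. The map $g$ is injective on each $C_j$. Let $m\geq4$ and $p_j=w_1\cdots w_j$. We want $g$ to be injective on the free products
\[V_2=C_1*C_2,\qquad V_j=\gen{p_{j-1}}*C_j\ \ (2<j<m-1),\qquad V_{m-1}=C_{m-1}*C_m.\]
Each single factor can be conjugated by changing the variables. (In a handle, $(x^t,t^{-1}y)$ conjugates the first factor by $t$ and $(x,yt)$ the second.) To \emph{twist} a cyclic block of factors with nontrivial product means to extend the centralizer of this product by $t$ and to conjugate the factors of the block by $t$. The result is a solution. Since $t\mapsto1$ undoes the twist, nontrivial elements stay nontrivial. We now use Lemma~\ref{lem:britton} repeatedly.

Some cyclically adjacent factors $w_{j-1},w_j$ do not commute. After twisting $w_{j-1}w_j$, the factors $w_j,w_{j+1}$ do not commute either. Going around once, we achieve this for all adjacent pairs. Next twist $w_jw_{j+1}$ for $j=2,\dots,m-1$ in turn. Inductively $p_{j-1}\ne1$, so afterwards $[p_{j-1},w_j]\ne1$ and $p_j\ne1$. Finally, for $2\le j\le m-2$ consider the four nontrivial blocks
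\[a=p_{j-1},\quad b=w_j,\quad c=w_{j+1},\quad d=w_{j+2}\cdots w_m .\]
After twisting $ab$ we have $[b,c]\ne1\ne[d,a]$. So none of $a,b,c,d$ commutes with $bc=(da)^{-1}$. Twisting $bc$ now makes $g$ injective on $V_j$, and also on $V_{m-1}$ if $j=m-2$.

For $x^{-1}x^yc^z=1$ we use the single group $V=C_1*C_3$. The element $[x,y]=(y^x)^{-1}y\neq 1$ commutes neither with $y$ nor with $y^x$, by malnormality. Extend the centralizer of $y$ by $t$ and replace $x$ by $tx$. This is a solution, and it is injective on $V$ by Britton's lemma.

\emph{Step 3: injectivity on $\wh\Pi$.} Form a graph of groups with the vertex groups of Step 2, and with a vertex group $H$ if there are boundary factors. There is an edge $\gen{p_j}$ between $V_j$ and $V_{j+1}$, an edge $\gen x$ with stable letter $y$ for each handle, and an edge $C_j$ leading to $H$ for each boundary factor. Let $\Pi$ be its fundamental group. If there are boundary factors, then $\Pi$ arises from $\wh\Pi$ by setting one variable $z$ to $1$, and $\wh\Pi=\Pi*\gen z$. Otherwise $\wh\Pi=H*\Pi$. The substitution
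\begin{equation}\label{eq:gauge}
x\mapsto x^h,\qquad y\mapsto y^h,\qquad z\mapsto zh\qquad\text{(for all variables)}
\end{equation}
preserves solutions. We use it now to view $g$ as a homomorphism $\Pi\to H_1$, where $H_1$ is the current group. It is enough to make this map injective, because then \eqref{eq:gauge} with a free element $h$ gives an injection of $\wh\Pi$.

Choose one oriented edge $e$ in each of the $\Oh(m)$ orbits of edges of the Bass--Serre tree. Extend the centralizer of $g(\operatorname{Stab}e)$ by a new letter $t_e$. Put $t_{\gamma e}=g(\gamma)t_eg(\gamma)^{-1}$ and $t_{\ov e}=t_e^{-1}$. Let $v$ be a base vertex, with stabilizer $H$ if there is such a vertex. If $e_1\cdots e_k$ is the geodesic from $v$ to $\gamma v$, let
\[g'(\gamma)=t_{e_1}\cdots t_{e_k}\,g(\gamma).\]
This is a homomorphism, and it agrees with $g$ on the stabilizer of $v$. For the variables we have $k\in\Oh(m)$.

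Let $A_e$ be the maximal abelian subgroup of $H_1$ containing $g(\operatorname{Stab}e)$. In each vertex group of Step 2 the three edge groups are maximal abelian, malnormal and pairwise non-conjugate. As $g$ is injective there, $A_e\ne A_{e'}$ for distinct edges at such a vertex. The same is true for distinct edges of the same orbit at a vertex of type $H$. Vertices of type $H$ are not adjacent. Hence at most two consecutive groups $A_{e_i}$ coincide, and if they do, then $t_{e_i}t_{e_{i+1}}$ involves two different new letters and lies outside $H_1$. The new group is the amalgam of $H_1$ with groups $A\times\Z^d$ along pairwise non-conjugate maximal abelian subgroups $A$. After merging these pairs, $t_{e_1}\cdots t_{e_k}$ is a reduced product in this amalgam. So $g'(\gamma)\notin H_1$ for $k\ge1$, and $g'$ is injective.
\end{proof}

\subsection{Surfaces}
A system is \emph{quadratic} if each variable occurs exactly twice or not at all. For each equation take a polygon whose sides spell the equation, insert a side labelled $1$ at every corner, and glue the two sides of each variable. We obtain a compact surface $S$. All vertices lie on $\partial S$, and the occurring variables are disjoint arcs. A \emph{labelling} is a homomorphism to a group from the fundamental groupoid of $S$, based at the vertices. Apart from the variables which do not occur, solutions are the same as labellings with the prescribed values on the boundary sides.

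\begin{proposition}\label{prop:surface}
Let $S$ be glued from polygons with $M$ sides in total. Let $g$ be a labelling in $H$ and $\phi$ a homeomorphism of $S$ fixing $\partial S$ pointwise. Then an ESLP of size $\poly(M)$ computes, from the values of $g$ on the sides, a labelling which has the same boundary values and dominates $g\phi$.
\end{proposition}
\begin{proof}
We may assume that $S$ is connected. Add an interior base point $*$ fixed by $\phi$, and extend $g$ to it. The cut-and-paste proof of the classification of surfaces consists of $\Oh(M)$ invertible substitutions by words of length $\Oh(M)$. So we may pass, by SLPs of polynomial size in both directions, to standard generators: loops $x,y$ at $*$ and a path $z$ from each boundary component to $*$.

If a boundary component has value $1$, then its variable $z$ is unconstrained. We give it a free element as value and close the component by a disc. Let $S'$ be the resulting surface. The other variables satisfy a standard equation with $m=2-\chi(S')$ factors, and their values under $g\phi$ are determined by the homeomorphism $\phi'$ induced on $S'$. An isotopy of $\phi'$ which moves $*$ changes these values by \eqref{eq:gauge}. We end the program by applying \eqref{eq:gauge} with a free element. Therefore $\phi'$ matters only up to isotopy relative to $\partial S'$.

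If $g(\pi_1S')=1$, then $g\phi'=g$. Suppose that $g(\pi_1S')$ is nontrivial and lies in a maximal abelian subgroup $C$. Under $g$ and under $g\phi'$ all elements $x$, $y$, $g(z)^{-1}z$ take values in $C$. For values in an abelian group containing $C$, the equation says only that the product of the squares, if any, is the same as for $g$. So Lemma~\ref{lem:linear} applies. This covers $\chi(S')\ge0$, where $\pi_1S'$ is virtually abelian.

Now let $g$ be non-abelian. Lemma~\ref{lem:standard} covers $\chi(S')\le-2$ and the one-holed torus. On a three-holed sphere $\phi'$ is a product of boundary twists, so it replaces each $z$ by some $c^kz$. We use $tz$ instead, where $t$ extends the centralizer of $c$. This proves the proposition whenever $S'$ is orientable.

Three surfaces remain: the two-holed projective plane, the one-holed Klein bottle, and the closed non-orientable surface of genus three. They have, respectively, two, one and one isotopy classes of simple closed curves with connected orientable complement \cite{Scha,Gen}. Fix such a curve. The mapping classes which can be represented by the identity on a neighbourhood of the curve form a subgroup of finite index. Write $\phi'=\phi_0\phi_1$, with $\phi_1$ in this subgroup and $\phi_0$ in a fixed finite set. We compute $g\phi_0$ by $\Oh(1)$ instructions, keep it on the neighbourhood, and apply the orientable case to the complement and to $\phi_1$.
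\end{proof}

A solution of a quadratic system over $F(A)$ is \emph{drawn by arcs} if there are disjoint co-oriented arcs in $S$, labelled by letters, with the following properties. Their endpoints lie on the sides labelled by letters, one on each, and the value of every side is the word spelled by its crossings with the arcs. Variables which do not occur may have any value.

\begin{corollary}\label{cor:arcs}
A solution of a quadratic system of size $M$ which is drawn by arcs has cost $\poly(M)$.
\end{corollary}
\begin{proof}
Matou\v sek, Sedgwick, Tancer and Wagner \cite[Thm.~1.2]{MSTW} proved the following. Given two systems of $\Oh(M)$ disjoint arcs each on a compact surface, orientable or not, some homeomorphism $\phi$ fixing the boundary pointwise moves the second system to one which crosses the first $\Oh(M^4)$ times. Apply this to the variables and to the arcs which draw the solution $q$. The moved arcs draw a solution $q_1$ of length $\Oh(M^4)$ with $q=q_1\phi$. Now use Proposition~\ref{prop:surface} for $g=fq_1$, and free elements for the variables which do not occur.
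\end{proof}

\section{Equations defined by maps of graphs}\label{sec:graph}
Graphs are finite and need not be connected. A \emph{morphism} maps vertices to vertices and edges to edges. A \emph{labelling} of a graph assigns group elements to oriented edges, and inverse elements to opposite edges. Let $p:P\to R$ be a morphism and $\theta$ a labelling of $P$. A \emph{descent} of $\theta$ consists of a labelling $T$ of $R$ and group elements $l(y)$ for the vertices $y$ of $P$ such that
\[\theta(e)=l(y)\,T(pe)\,l(y')^{-1}\quad\text{for every edge $e$ from $y$ to $y'$}.\]
The following lemma is related to the description of free factors by identifications of vertices in \cite{Pud}.

\begin{lemma}\label{lem:fold}
Let $P$ and $R$ have at most $M$ vertices and edges. Assume that $p$ is a composite of morphisms $P\to P_1\to R$, where the first is injective on edges and the second is a homotopy equivalence. Then there is an SLP of size $\Oh(M^2)$, whose inputs are the values of $\theta$ and some parameters, with the following property. In every group and for every $\theta$, the outputs for all values of the parameters are exactly the descents of $\theta$.
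\end{lemma}
\begin{proof}
For a morphism which is injective on edges, $l$ is arbitrary, and $T$ is determined on the image and arbitrary elsewhere. For a fold of two edges $e_1,e_2$ with the same origin and different ends $y_1,y_2$, the only condition on $l$ is $\theta(e_1)l(y_1)=\theta(e_2)l(y_2)$. It determines $l(y_2)$, and then $T$ is determined. In both cases size $\Oh(M)$ suffices.

If $(T_1,l_1)$ is a descent of $\theta$ along $p_1$ and $(T_2,l_2)$ is a descent of $T_1$ along $p_2$, then $(T_2,\,l_1\cdot(l_2\circ p_1))$ is a descent along $p_2p_1$. Every descent along $p_2p_1$ arises in this way, even with $l_2=1$. So it is enough to factor $p$ into $\Oh(M)$ maps of the two kinds.

Fold $P_1$ until it is immersed in $R$ \cite{Sta}. Since $P_1\to R$ is a homotopy equivalence, the edges of each fold have different ends, and the final immersion is an embedding. Follow the image of $P$. In each step it is unchanged, or two of its vertices are identified, or two of its edges are folded. The last two events reduce its number of vertices, so they occur at most $M$ times.
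\end{proof}

Now let $\tau:R\to R'$ be a homotopy equivalence which maps vertices to vertices and edges to edge paths. We read paths in $R'$ as elements of the free group $F'$ on its edges. For each $X$ in some index set let $x_X$ be a vertex of $R$, and let $\ell_X$ be a path in $R'$ from a vertex $y_X$ to $\tau(x_X)$. We consider a system $\cT$ over $F'$ with variables $L_X$ and $T_e$, where $e$ runs over the edges of $R$. Its equations have the form
\begin{equation}\label{eq:graph}
L_X\,T(u)=v\,L_Y .
\end{equation}
Here $u$ is a path from $x_X$ to $x_Y$, $T(u)$ is the corresponding word in the $T_e$, and $v$ is a path from $y_X$ to $y_Y$.

\begin{proposition}\label{prop:graph}
Let $R$ and $\cT$ have size at most $M$. If $T_e=\tau(e)$, $L_X=\ell_X$ is a solution of $\cT$, then it has cost $\poly(M)$.
\end{proposition}
There is no assumption on the lengths of $\tau(e)$ and $\ell_X$. The square complex in the proof is modelled on Guirardel's core \cite{Gui}, and the collapses on those of the Rips machine \cite{BF}.

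\begin{proof}
\emph{A square complex.} Let $D$ be large. For a vertex $x$ of $R$ let $B_x$ be the tree whose vertices are the pairs $(x,\gamma)$, where $\gamma$ is a reduced path of length at most $D$ starting at $\tau(x)$. For an edge $e$ from $x$ to $x'$, the vertices $(x,\gamma)\in B_x$ with $(x',\tau(e)^{-1}\gamma)\in B_{x'}$ span a nonempty subtree $B_e$, an intersection of two balls. Attach $B_e\times e$ to $B_x$ and $B_{x'}$ accordingly. We get a finite square complex $K$, and the projection $p:K\to R$ is a homotopy equivalence.

The edges of the trees $B_x$ are \emph{vertical}, and they are labelled by edges of $R'$. The other edges are \emph{horizontal} and get the label $1$. An edge path $\zeta$ from $(x,\gamma)$ to $(x',\gamma')$ has the label $\gamma^{-1}\tau(p\zeta)\gamma'$. A reduced horizontal cycle would therefore project to a reduced cycle killed by $\tau$. So the horizontal edges form a forest. Let $D_h$ (resp.\ $D_v$) be the graph whose vertices are the horizontal (resp.\ vertical) edges and whose edges are the squares. Both are forests: $D_h$ is the union of the $B_e$, and $D_v$ immerses in the horizontal forest.

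Let $z_X=(x_X,\ell_X^{-1})$. For each equation \eqref{eq:graph} start at $z_X$, follow $v$ vertically and then $u$ horizontally. For large $D$ this path exists, and it ends at $z_Y$. Call the edges of these paths \emph{protected}. There are at most $M$ of them. As long as an unprotected edge lies in exactly one square, delete the edge and the square. This leads to a deformation retract $K_1$ of $K$. Let $K_0\subseteq K_1$ be the union of the remaining closed squares, the protected edges and the vertices $z_X$.

\emph{A quadratic system.} From now on $D_h$ and $D_v$ refer to $K_0$. An edge of $K_0$ is \emph{special} if it is protected or lies in at least three squares. Every other edge lies in exactly two squares. So the forests $D_h$ and $D_v$ have at most $M$ leaves. Hence there are $\Oh(M)$ special edges, and $\Oh(M)$ incidences between special edges and squares. The special horizontal edges cut the set of squares into $\Oh(M)$ \emph{strips} of width one. Each of the two sides of a strip is a simple path in the vertical forest.

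In the vertical forest of $K_0$ mark the $z_X$, the ends of special edges, and the vertices of degree at least three. A vertex which is not of the first two kinds lies on a horizontal edge with two squares, so it has vertical degree at least two. Thus $\Oh(M)$ vertices are marked, and they cut the vertical forest into $\Oh(M)$ segments. Regard special vertical edges as constants, given by their labels, and the other segments as variables. For each strip write the equation that its two sides are equal. Sides begin and end at marked vertices, so each variable occurs exactly twice. We obtain a quadratic system $\cQ$ of size $\Oh(M)$. The labels in $K_0$ give a solution $q$. It is drawn by the horizontal midlines of the squares, which form arcs because $D_v$ is a forest.

\emph{Back to $\cT$.} In $K_0$ contract each vertical tree to a vertex and each square to a horizontal edge. This gives a graph $P$ of size $\Oh(M)$, whose edges are the components of $D_h$. In the same way $K_1$ gives a homotopy equivalent graph $P_1$. The morphisms $P\to P_1\to R$ satisfy the hypothesis of Lemma~\ref{lem:fold}. We add the parameters of that lemma to $\cQ$, as variables which do not occur.

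Consider a solution of $f(\cQ)$ in any group. Choose a marked root in each vertical tree. For a marked vertex $z$ let $[z]$ be its vertical tree, and let $h(z)$ be the value of the vertical path from the root to $z$. Each edge of $P$ is the image of a special horizontal edge from some $z$ to some $z'$. We label it by $\theta=h(z)h(z')^{-1}$. By the equations of $\cQ$ this does not depend on the choice. Let $(T,l)$ be the descent of $\theta$ computed by Lemma~\ref{lem:fold}, and put $k(z)=h(z)^{-1}l([z])$. A protected edge $\zeta$ from $z$ to $z'$, horizontal or vertical, has the value $k(z)T(p\zeta)k(z')^{-1}$. Multiplying along the path of \eqref{eq:graph} gives $f(v)=k(z_X)T(u)k(z_Y)^{-1}$. So $T$ and $L_X=k(z_X)$ solve $f(\cT)$.

For the solution $q$, one possible descent is $T=\tau$ together with $l([z])=\gamma^{-1}$, where $(x,\gamma)$ is the root of $[z]$. It yields $L_X=\ell_X$. Extend $q$ by parameters which produce this descent. We have found one SLP of size $\Oh(M^2)$ which maps solutions of $f(\cQ)$ to solutions of $f(\cT)$, and $q$ to the given solution. The result follows from Corollary~\ref{cor:arcs}.
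\end{proof}

\section{Word equations}\label{sec:word}
In this section $\cW$ is a system of size $n$ which consists of equations $Z=XY$ and $X=a$ with $a\in A$. We fix a solution $\sigma$ in the free monoid with involution $A^*$, all of whose values are reduced words. The alphabet may be infinite. Our aim is to bound the cost of $\sigma$ as a solution over $F(A)$. After deleting and identifying variables we may assume that no value is empty. We also assume that with $Z=XY$ the system contains $\ov Z=\ov Y\,\ov X$. We write $|X|$ for $|\sigma(X)|$.

\subsection{Intervals and generic solutions}
An \emph{interval} consists of a variable $X$ and a segment $[s,t]$ with integers $0\le s<t\le|X|$. Its \emph{centre} is $(s+t)/2$, its \emph{middle} is $[s+1,t-1]$ (which may be empty), and it \emph{crosses} the positions strictly between $s$ and $t$. An equation $Z=XY$ defines the \emph{cut} $|X|$ in $Z$, and it identifies each interval of $X$ or $Y$ with an interval of $Z$. These \emph{elementary steps} generate an equivalence relation. The members of a \emph{class} are called its \emph{occurrences}. Equivalent intervals carry the same word, and their corresponding subintervals are equivalent. Reflection from $X$ to $\ov X$ defines an involution on classes, and $I\ne\ov I$ because the words are reduced. Intervals which carry the same word need not be equivalent.

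The next lemma is the passage to the generic solution of \cite[Sec.~3.2]{DKM}, see also \cite{PR,DGH}.

\begin{lemma}\label{lem:generic}
At an additional cost $\Oh(n)$ we may assume that every class of length at least two has an occurrence which crosses a cut.
\end{lemma}
\begin{proof}
Write $\sigma=\omega\circ\wt\sigma$, where $\wt\sigma$ is a solution over some alphabet and $\omega$ is a non-erasing morphism fixing the constants. Choose $\wt\sigma$ of minimal total length. Its values are reduced. Suppose that a class $J$ of $\wt\sigma$ violates the assertion. Then an elementary step which applies to a subinterval of an occurrence of $J$ applies to the whole occurrence. So the class $J'$ of the first two letters of $J$ violates it as well. Factorize all values at those positions which are not centres of occurrences of $J'$ or $\ov{J'}$, and take the factors as letters. This gives a shorter $\wt\sigma$, a contradiction.

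Each letter in $\wt\sigma$ is now the value of a variable or occurs next to a cut, so there are $\Oh(n)$ letters. Given $f$, define $f'$ by keeping the constants and sending the other letters to free elements. Then $f'\wt\sigma$ dominates $f\sigma$.
\end{proof}

\subsection{Window graphs}
Let $\cU$ be a set of classes which is closed under the involution and under enlarging intervals. Its intervals are called \emph{large}. All others, and the empty interval, are \emph{small}. A variable $X$ is large if $[0,|X|]$ is large. A \emph{window} is a large interval with a small middle. The graph $R(\cU)$ has a vertex $\{I,\ov I\}$ for each class $I$ of windows. For each class $J$ of windows whose prefix $J^-$ of length $|J|-1$ is large, and hence a window, it has an edge named $J$ between the vertices of $J^-$ and $J$.

Each centre belongs to at most one window. In a large variable $X$ the centres of windows form a range of consecutive half-integers. The first window is a prefix of $X$, and the last is a suffix. No window lies in the middle of another, so the successor of a window $[s,t]$ is $[s+1,t]$ or $[s,t+1]$. Hence the windows of $X$ define a path $\sigma_\cU(X)$ in $R(\cU)$, and $\sigma_\cU(\ov X)$ is the reverse path. These paths cover the graph. They do not backtrack. Indeed, the path enters an occurrence of $I$ by the edge $I$ or by an edge $J$ with $J^-=\ov I$, and it leaves by the edge $\ov I$ or by an edge $J$ with $J^-=I$.

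For $\cU\subseteq\cU'$ there is a morphism $R(\cU)\to R(\cU')$. It shrinks each window to the $\cU'$-window with the same centre.

The \emph{extension graph} $E(I)$ of a class $I$ is bipartite. Its left (resp.\ right) vertices are the classes of length $|I|+1$ with suffix (resp.\ prefix) $I$. Each class with middle $I$ is an edge, which joins its prefix to its suffix. A class is \emph{whole} if one of its occurrences is an entire variable. It is \emph{regular} if it is not whole and $E(I)$ is a tree.

\begin{proposition}\label{prop:euler}
All but $\Oh(n)$ classes are regular. We have $-\chi(R(\cU))\le\Oh(n)$ for all $\cU$. If all classes in $\cU'\setminus\cU$ are regular, then $R(\cU)\to R(\cU')$ is a homotopy equivalence.
\end{proposition}
\begin{proof}
Let $b_0(I)$ and $b_1(I)$ be the Betti numbers of $E(I)$. An occurrence of $I$ which is not an entire variable extends by one letter on at least one side. If it extends on both sides, then the two extensions are adjacent in $E(I)$. So it determines a component of $E(I)$, and all components arise in this way. Two such occurrences related by an elementary step have equivalent extensions on at least one side, and hence determine the same component. It follows that $b_0(I)=1$ if $I$ is not whole. If $I$ is whole, then each component is determined by the copy of $X$ or $Y$ inside $Z$ for some equation $Z=XY$. Thus the sum of $b_0(I)$ over the $\Oh(n)$ whole classes is in $\Oh(n)$.

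We pass from $\cU$ to $\cU'$ by adding pairs $\{I,\ov I\}$ in order of decreasing length. Consider one such step. The one-letter extensions of $I$ are windows before and after. The classes with middle $I$ cease to be windows. Each of them was a vertex of degree two, joined to its prefix and its suffix. The class $I$ becomes a window, with one edge for each vertex of $E(I)$. Nothing else changes. In other words, a subdivided copy of $E(I)$, attached to the rest of the graph along the vertices of $E(I)$, is replaced by the cone over these vertices. If $E(I)$ is a tree, this is a homotopy equivalence. In general the Euler characteristic increases by $1-b_0(I)+b_1(I)$. Starting from the empty set we obtain
\[\chi(R(\cU))=\sum_{\{I,\ov I\}\subseteq\cU}\bigl(1-b_0(I)+b_1(I)\bigr).\]
This gives the lower bound for $\chi$. On the other hand $R(\cU)$ has at most $n$ components, so $\chi(R(\cU))\le n$. If $\cU$ contains all classes, we conclude that $\sum_I b_1(I)\in\Oh(n)$.
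\end{proof}

Mark the ends of the paths $\sigma_\cU(X)$ and the vertices of degree at least three. All other vertices have degree two. By the bound on $\chi$ there are $\Oh(n)$ marked vertices, and they cut $R(\cU)$ into $\Oh(n)$ \emph{branches}. Choose one edge in each branch. Every path then spells a word in the free group on the branches, by recording the chosen edges only.

\subsection{Levels}
We measure the scale of an interval by a period rather than by its length. This keeps high powers out of the equations below. A positive integer $p$ is a \emph{period} of an interval $I$ if any two subintervals of $I$ of length at most $4p$ which differ by a shift by $p$ are equivalent. Let $\per(I)\le|I|$ be the least period. It depends only on $\{I,\ov I\}$, and it does not increase when we pass to a subinterval. For $k\geq0$, \emph{level} $k$ is given by $\cU_k=\{I\mid\per(I)>k\}$. We write $R_k$ and $\sigma_k$ accordingly, and $F_k$ for the free group on the branches of $R_k$. We let $\sigma_k(X)=1$ if $X$ is small.

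\begin{lemma}\label{lem:window}
Let $I$ be a class of windows of level $k$. Two occurrences of $I$ in one variable differ by a shift of at least $\per(I)$, and $|I|\le4\per(I)$. In particular, at most four occurrences of $I$ cross a given position.
\end{lemma}
\begin{proof}
A shift between two occurrences is a period of $I$, which gives the first claim. Let $q=\per(I)$ and suppose that $|I|>4q$. The middle of $I$ has a period $p\le k<q$. Let $d=\gcd(p,q)\le q/2$ and $1\le m\le4d$. The classes of the consecutive subintervals of length $m$ of $I$ form a word $w$ with period $q$. Without its first and last letter, $w$ has period $p$ and length $|I|-m-1\ge2q$. By Fine and Wilf this part has period $d$. As it has at least $q$ letters and $d$ divides $q$, all of $w$ has period $d$. So $d<q$ is a period of $I$, a contradiction.
\end{proof}

For an equation $Z=XY$, the windows of $Z$ are those of $X$, followed by those which cross the cut, followed by those of $Y$. Hence
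\[\sigma_k(Z)=\sigma_k(X)\,u_k\,\sigma_k(Y),\]
where $u_k$ depends on the equation. It is a path between marked vertices, or $1$ if $Z$ is small. By Lemma~\ref{lem:window} it visits each vertex $\Oh(1)$ times, so it has length $\Oh(n)$ in $F_k$. By Lemma~\ref{lem:generic} each edge of $R_k$, and hence each branch, lies on one of the paths $u_k$.

Let $\cW_k$ be the following system over $F_k$. It contains $Z=Xu_kY$ for each equation $Z=XY$, and $X=1$ whenever $X$ is small or $|X|=1$. Then $\sigma_k$ solves $\cW_k$.

\begin{lemma}\label{lem:run}
Let $W$ be an interval of $X$ with $\per(W)\le k+1$. A subpath of $\sigma_k(X)$ whose centres lie in $W$ spells a word $\alpha\beta^m\gamma$ with $|\alpha|+|\beta|+|\gamma|\in\Oh(n)$.
\end{lemma}
\begin{proof}
The windows which are not contained in $W$ cross an end of $W$. They form an initial and a final part of the subpath, and these spell words of length $\Oh(n)$ by Lemma~\ref{lem:window}. If a window is contained in $W$, then both have least period $q=k+1$, and the window has length at most $4q$. Consider two such windows whose centres differ by $q$. The shorter one, shifted to the centre of the other, stays in $W$. So the shifted interval is an equivalent window, and it must be the other one. Thus the central part of the subpath is periodic. Each class occurs at most once in a period by Lemma~\ref{lem:window}, so a period spells a word of length $\Oh(n)$.
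\end{proof}

\subsection{Changing the level}
Let $i<j$, and let ``large'' and ``small'' refer to level $j$. Shrinking defines a map $R_j\to R_i$ and a homomorphism $\tau:F_j\to F_i$. For a large variable $X$ we have
\[\sigma_i(X)=\ell_X\,\tau(\sigma_j(X))\,\ell_{\ov X}^{-1},\]
where $\ell_X$ is the part of $\sigma_i(X)$ up to the centre of the first window of level $j$.

The \emph{transfer system} $\cT_{ij}$ over $F_i$ has a variable $T_e$ for each branch $e$ of $R_j$, a variable $L_X$ for each large $X$, and a variable $V_X$ for each small $X$. Here $V_{\ov X}=V_X^{-1}$, whereas $L_X$ and $L_{\ov X}$ are unrelated. The equations are as follows.
\begin{itemize}
\item $V_X=1$, whenever $X=1$ belongs to $\cW_i$.
\item $V_Z=V_Xu_iV_Y$, for each equation $Z=XY$ with $Z$ small.
\item $P\,T(u_j)=u_i\,Q$, for each equation $Z=XY$ with $Z$ large. If $X$ is large, then $P=L_{\ov X}$ and we add $L_Z=L_X$; otherwise $P=V_X^{-1}L_Z$. If $Y$ is large, then $Q=L_Y$ and we add $L_{\ov Z}=L_{\ov Y}$; otherwise $Q=V_YL_{\ov Z}$.
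\end{itemize}
This system has size $\Oh(n^2)$. It has the \emph{standard solution} $T_e=\tau(e)$, $L_X=\ell_X$, $V_X=\sigma_i(X)$. Let $f$ be a homomorphism from $F_i$ to a group and $(T,L,V)$ a solution of $f(\cT_{ij})$. We view $T$ as a homomorphism defined on $F_j$. Substitution shows that for each solution $\rho$ of $T(\cW_j)$ the assignment
\begin{equation}\label{eq:transfer}
X\mapsto L_X\,\rho(X)\,L_{\ov X}^{-1}\quad(X\text{ large}),\qquad X\mapsto V_X\quad(X\text{ small})
\end{equation}
solves $f(\cW_i)$. For the standard solution and $\rho=\tau\sigma_j$ it returns $\sigma_i$.

\begin{lemma}\label{lem:transfer}
The standard solution of $\cT_{ij}$ has cost $\poly(n)$ in each of the following cases.
\begin{enumerate}
\item All classes $I$ with $i<\per(I)\le j$ are regular.
\item We have $j=i+1$.
\end{enumerate}
\end{lemma}
\begin{proof}
In the first case the same variables are large at both levels. So all $V_X$ equal $1$, the equations with small $Z$ are trivial, and the others have the form \eqref{eq:graph}. Let $R$ be $R_j$ with the branches as edges. Let $R'$ arise from $R_i$ by contracting all edges which were not chosen. By Proposition~\ref{prop:euler} the map $R\to R'$ is a homotopy equivalence, and Proposition~\ref{prop:graph} applies.

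In the second case we use Lemmas~\ref{lem:run} and~\ref{lem:powers}. It is enough to show that each value is spelled by a subpath of some $\sigma_i(X)$ whose centres are covered by $\Oh(1)$ intervals of period at most $j$. This is clear for $V_X$. A window of level $j$ is covered by three such intervals: its middle and its two outer letters. The centres of $\ell_X$ lie in the first window of level $j$ of $X$. Finally, a branch $e$ is part of a path $u_j$. The first and the last window of $u_j$ both reach the cut, so together they contain all centres of $u_j$.
\end{proof}

\begin{theorem}\label{thm:word}
Every solution of $\cW$ in reduced words has cost $\poly(n)$.
\end{theorem}
\begin{proof}
By Proposition~\ref{prop:euler} there are levels $0=k_0<\dots<k_r$ with $r\in\Oh(n)$ such that Lemma~\ref{lem:transfer} applies to any two consecutive ones, and all variables are small at level $k_r$. Let $f:F(A)\to H$ be given. For each of these levels $k$ we compute a homomorphism $f_k$ from $F_k$ to an extension of $H$, and elements $a_X,b_X$, with two properties.
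\begin{enumerate}
\item For each solution $\rho$ of $f_k(\cW_k)$, also in further extensions, $X\mapsto a_X\rho(X)b_X$ solves $f(\cW)$.
\item For $\rho=f_k\sigma_k$ this solution dominates $f\sigma$.
\end{enumerate}

The windows of level $0$ are the intervals of length one or two. From each pair $\{a,\ov a\}$ select one letter. Put $\lambda(a)=a$ if $a$ is selected and $\lambda(a)=1$ otherwise, so that always $a=\lambda(a)\lambda(\ov a)^{-1}$. If an edge $J$ of $R_0$ carries the word $ab$, label it by $\lambda(\ov a)^{-1}$ in the direction from $J^-$ to $J$. This defines $\tau_0:F_0\to F(A)$. Let $\lambda_X$ be the value of $\lambda$ on the first letter of $\sigma(X)$. Then
\[\sigma(X)=\lambda_X\,\tau_0(\sigma_0(X))\,\lambda_{\ov X}^{-1},\qquad \tau_0(u_0)=\lambda_{\ov X}^{-1}\lambda_Y\ \text{ for } Z=XY.\]
So $f_0=f\tau_0$, $a_X=f(\lambda_X)$ and $b_X=f(\lambda_{\ov X})^{-1}$ have both properties. Each branch lies on a path $u_0$ and so has at most two edges. Hence this takes $\Oh(n)$ instructions.

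To pass from $i$ to the next level $j$, compute by Lemma~\ref{lem:transfer} a solution $(T,L,V)$ of $f_i(\cT_{ij})$ which dominates the image of the standard solution. Put $f_j=T$ and update $a_X,b_X$ by \eqref{eq:transfer}. The first property is preserved. So is the second, since \eqref{eq:transfer} with $\rho=T\sigma_j$ dominates $f_i\sigma_i$. Note that the long words $\sigma_j(X)$ are not evaluated by the program. At the last level they are all empty, and $X\mapsto a_Xb_X$ is the required solution.
\end{proof}

\section{Free products of abelian groups}
Let $\wt G=F(\Sigma)*P_1*\dots*P_r$, where $\Sigma$ is a finite alphabet and the $P_i$ are nontrivial finitely generated free abelian groups. We fix a finite set of generators which consists of $\Sigma$ and generators of the $P_i$. Elements of $\wt G$ have normal forms over the alphabet $\Delta=\Sigma\cup\bigcup_i(P_i\setminus\{1\})$. These are the reduced words in which no two adjacent letters lie in the same $P_i$. We write $|g|_\Delta$ for their length.

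\begin{theorem}\label{thm:product}
Let $\pi:\wt G\to H$ be a homomorphism which is injective on each $P_i$. Let $\sigma$ be a solution of a system $\cS$ of size $n$ over $\wt G$. Then an ESLP of size $\poly(n)$ computes, from the images of the generators, a solution of $\pi(\cS)$ which dominates $\pi\sigma$.
\end{theorem}
\begin{proof}
We may assume that the equations have the form $XY=Z$ or $X=a$ with a generator $a$. For $XY=Z$ the normal forms factorize as
\[\sigma(X)=p\,a\,\ov q,\qquad\sigma(Y)=q\,b\,s,\qquad\sigma(Z)=p\,c\,s,\]
where $a,b,c$ are all empty or are letters of one $P_i$ with $ab=c$. Take $p,q,s$ as new variables and $a,b,c$ as constants. After triangulation we get a system $\cW$ of size $\Oh(n)$ as in Section~\ref{sec:word}, with a solution in reduced words over $\Delta$. A solution of $f(\cW)$ solves $\pi(\cS)$, provided that $f$ respects the relations $ab=c$ above and agrees with $\pi$ on the constants of $\cS$.

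For each $i$ these conditions form a linear system for the values of the $\Oh(n)$ constants of $\cW$ which lie in $P_i$. It is solvable in $P_i$, so it has a solution with coordinates of polynomial binary size. By Lemma~\ref{lem:linear} we compute values which satisfy the conditions and dominate the values under $\pi$. Let $f$ have these values, and let it agree with $\pi$ on all other letters of $\Delta$. Then $f\sigma$ dominates $\pi\sigma$. Now apply Theorem~\ref{thm:word}. By Lemma~\ref{lem:generic} its program reads $f$ only on the constants of $\cW$.
\end{proof}

\section{Hyperbolic and toral relatively hyperbolic groups}
We fix a finitely generated \emph{toral relatively hyperbolic} group $G$. This means that $G$ is torsion-free and hyperbolic relative to abelian subgroups $P_1,\dots,P_r$. Torsion-free hyperbolic groups, and in particular free groups, are the case $r=0$. Until Theorem~\ref{thm:main} we assume that $G$ is non-abelian. The group $G$ is CSA \cite{Gro}, and a maximal abelian subgroup is conjugate to some $P_i$ or is generated by a loxodromic element \cite{Osin}. Let $\Sigma$ generate $G$, and let $\pi:\wt G\to G$ be the natural map. From now on all programs have generators of $G$ as inputs.

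\subsection{Lifting solutions}
We use two known results. The first is the theorem on canonical representatives, due to Rips and Sela \cite{RS} for $r=0$ and to Dahmani \cite[Sec.~3]{Dah} in general. The linear dependence on $n$ comes from \cite[Thm.~2.22]{Dah1}; see also the proofs of \cite[Thms.~5.3 and~6.3]{DKM}.
\begin{quote}
There is a constant $\kappa$ with the following property. Given $n$ triples $(g_1,g_2,g_3)$ in $G$ with $g_1g_2g_3=1$, one can choose a preimage $\wt g\in\wt G$ of each element $g$ involved such that $|\wt g|_\Delta\le\kappa|g|_\Sigma+\kappa$, and such that in each triple $\wt g_j=l_jc_jl_{j+1}^{-1}$ for some $l_j,c_j\in\wt G$ with $|c_j|_\Delta\le\kappa n$ (indices modulo $3$).
\end{quote}
The second is the linear relative isoperimetric inequality \cite{Osin}. There is a finite set of \emph{relators} in $\ker\pi$ such that each $w\in\ker\pi$ is a product in $\wt G$ of $\Oh(|w|_\Delta)$ conjugates of relators.

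\begin{proposition}\label{prop:dominate}
For every solution $\sigma$ of a system $\cS$ of size $n$ over $G$, some ESLP of size $\poly(n)$ computes a solution of $\cS$ which dominates $\sigma$.
\end{proposition}
\begin{proof}
We may assume that $\cS$ consists of equations $XYZ=1$, without inverses of variables, and equations $Xa^{-1}=1$ with $a\in\Sigma\cup\{1\}$. Lift the values of $\sigma$ to canonical representatives. Each left-hand side $w$ then evaluates to a conjugate of an element of $\ker\pi$ of length $\Oh(n)$ over $\Delta$. Replace $w=1$ by $w=r_1^{W_1}\cdots r_m^{W_m}$, with $m\in\Oh(n)$ suitable relators $r_j$ and new variables $W_j$. We obtain a system of size $\Oh(n^2)$ over $\wt G$ with a solution which lifts $\sigma$. Its image under $\pi$ is equivalent to $\cS$. Apply Theorem~\ref{thm:product}.
\end{proof}

\subsection{Small exponents}
It remains to turn an ESLP into an SLP. Let $C$ be a maximal abelian subgroup of $G$. By a \emph{triple} we mean a triple $(U,V,W)$ of cosets in $G/C$ with $U\ne V\ne W$. The next lemma is a standard argument with projections, compare \cite{BBF}. What matters is that the constant does not depend on $C$.

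\begin{lemma}\label{lem:narrow}
There is a constant $\nu$ such that for every $C$ there is a set of \emph{narrow} triples, invariant under $G$ and under reversal, with the following properties.
\begin{enumerate}
\item For each triple $(U,C,W)$, at most $\nu$ elements $a\in C$ make $(U,C,aW)$ narrow.
\item Every periodic bi-infinite sequence of cosets in which neighbours are distinct has three consecutive terms which form a narrow triple.
\end{enumerate}
\end{lemma}
\begin{proof}
We choose a hyperbolic $G$-graph and a $C$-invariant quasiconvex set $Y$ of vertices. All implicit constants will depend only on $G$. For $V=gC$ let $Y_V=gY$, and let $\operatorname{pr}_V$ be the set-valued nearest point projection to $Y_V$. We need a bound $D$ for the diameters of the sets $\operatorname{pr}_V(Y_U)$ with $U\ne V$.

If $C$ is parabolic, we may assume $C=P_i$. Take the cusped graph of \cite{GM}, which is locally finite, and let $Y$ be the horoball of $P_i$. Projections of its other translates lie at depth zero, where $C$ acts simply transitively, and $D\in\Oh(1)$.

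Otherwise $C=\gen c$. Take the relative Cayley graph, on which $G$ acts acylindrically \cite[Prop.~5.2]{Osin2}. Let $Y$ be the union of the $(1,\delta')$-quasi-geodesics between the fixed points of $c$, for a suitable constant $\delta'$. The stable translation length $\|c\|$ has a uniform positive lower bound \cite[Lem.~2.2]{Bow}, and $c^i$ shifts $Y$ by $i\|c\|$ up to a uniform error. We claim that $D\in\Oh(\|c\|)$. Suppose that $gY$ has a projection to $Y$ of diameter $L\|c\|$, where $L$ is a large constant. Then $Y$ and $gY$ are uniformly close along a segment of about this length. There $c$ and $c'=gc^{\pm1}g^{-1}$, for one choice of the sign, shift in the same direction. The elements $c^{-i}c'^{\,i}$ with $0\le i\le L/2$ move two distant points by a uniformly bounded amount. By acylindricity two of them coincide, and by malnormality $g\in C$. This proves the claim.

For uniformly quasiconvex sets in a hyperbolic graph, thinness of quadrilaterals gives a constant $K$ such that for all $x,U,V$ the set $\operatorname{pr}_U(x)$ lies within $K$ of $\operatorname{pr}_U(Y_V)$, or $\operatorname{pr}_V(x)$ lies within $K$ of $\operatorname{pr}_V(Y_U)$. (This is the Behrstock inequality.) Call $(U,V,W)$ narrow if the distance between the sets $\operatorname{pr}_V(Y_U)$ and $\operatorname{pr}_V(Y_W)$ is at most $2K$.

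If $a$ and $a'$ both make the triple in the first assertion narrow, then $a^{-1}a'$ moves the points of $\operatorname{pr}_C(Y_W)$ by at most $4K+3D$. In both cases above only $\Oh(1)$ elements of $C$ do so.

Now let $(V_i)$ have period $m$ and contain no narrow triple. Choose $x\in\operatorname{pr}_{V_0}(Y_{V_1})$. We show that $\operatorname{pr}_{V_i}(x)$ lies within $K$ of $\operatorname{pr}_{V_i}(Y_{V_{i-1}})$ for all $i\ge1$. This is clear for $i=1$. If it holds for $i$, then $\operatorname{pr}_{V_i}(x)$ is more than $K$ away from $\operatorname{pr}_{V_i}(Y_{V_{i+1}})$, and the inequality gives it for $i+1$. For $i=m$ it says that $(V_{-1},V_0,V_1)$ is narrow, a contradiction.
\end{proof}

For $1\neq c\in G$ and $k\in\Z$ let $\rho_k:G(c,t)\to G$ be the retraction $t\mapsto c^k$.

\begin{lemma}\label{lem:few}
Let $1\ne y\in G(c,t)$ be computed by $s$ instructions. Each of them returns $t$, an arbitrary element of $G$, a product of two earlier results, or an arbitrary integer power of an earlier result. Then $\rho_k(y)=1$ holds for at most $\Oh(s)$ integers $k$. The constant depends only on $G$.
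\end{lemma}
\begin{proof}
Let $C=C_G(c)$ and $\wh C=C\times\gen t$, and consider the Bass--Serre tree of $G*_C\wh C$ with the base vertex $v=G$. A \emph{turn} is an unoriented geodesic of length four whose midpoint is a coset of $\wh C$. Up to translation its vertices are $g\wh C,\,G,\,\wh C,\,t^eG,\,t^eh\wh C$ with $g,h\in G\setminus C$ and $e\ne0$. Under $\rho_k$ it gives the triple $(gC,C,c^{ke}hC)$. So for each orbit of turns there are at most $\nu$ values of $k$ for which the triple is narrow.

We count the orbits of turns which occur on the geodesics $[v,xv]$, where $x$ runs over the computed elements. Each instruction adds $\Oh(1)$ orbits. Indeed, $[v,xx'v]$ is the union of a segment of $[v,xv]$ and a segment of $x[v,x'v]$. If $x$ is elliptic, then it fixes the midpoint $w$ of $[v,xv]$, and $[v,x^mv]$ is the union of a segment of $[v,w]$ and a segment of $x^m[v,w]$. If $x$ is hyperbolic, let $w$ be the projection of $v$ to its axis. Up to a power of $x$, a turn on the axis lies in $[w,xw]\subseteq[v,xv]$ or contains $w$. So the axis has $\Oh(1)$ new orbits. For $m\neq 0$ the geodesic $[v,x^mv]$ consists of $[v,w]$, a segment of the axis, and $x^m[w,v]$.

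Thus, if $y$ is hyperbolic, its axis contains $\Oh(s)$ orbits of turns. If $\rho_k(y)=1$, then the cosets of $\wh C$ on the axis map to a periodic sequence in $G/C$. By Lemma~\ref{lem:narrow} one of the turns gives a narrow triple, which leaves $\Oh(\nu s)$ values of $k$. If $y$ is elliptic, then it is conjugate into $G$ or $\wh C$, and there is at most one such value.
\end{proof}

\begin{proposition}\label{prop:special}
Let an ESLP of size $s$ over $G$ construct the extension $G'$. Then there is a retraction $\rho:G'\to G$ which kills no nontrivial result of the program, and such that the images of all results are computed by an SLP of size $\Oh(s\log s)$.
\end{proposition}
\begin{proof}
Let $G_0=G$ and $G_i=G_{i-1}(c_i,t_i)$ for $1\le i\le d$ be the groups which are constructed. Every $(k_1,\dots,k_d)\in\Z^d$ defines a retraction, the composite of the maps $t_i\mapsto c_i^{k_i}$.

We first show by induction on $d$ that for every finite subset of $G_d\setminus\{1\}$ some tuple kills none of its elements. Write the elements as reduced words in the HNN extension $G_d$ of $G_{d-1}$. Choose $\rho':G_{d-1}\to G$ such that it kills neither $c_d$, nor those given elements which lie in $G_{d-1}$, nor a nontrivial commutator of $c_d$ with a coefficient of these words. Then $\rho'$ extends to a homomorphism $G_d\to G(\rho'(c_d),t)$ under which the words stay reduced. Lemma~\ref{lem:few} provides $k_d$.

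Take such a tuple for the nontrivial results of the program. We change its entries one at a time. Fix all $k_j$ with $j\neq i$, and let $c\in G$ be the image of $c_i$, which does not depend on $k_i$. If $c=1$, put $k_i=0$. Otherwise run the program in $G(c,t)$, using $t$ for $t_i$ and the $k_j$-th power of the value of $c_j$ for every other $t_j$. This is a computation as in Lemma~\ref{lem:few}, and applying $\rho_k$ to it gives the images for $k_i=k$. The relevant results are nontrivial, as the present value of $k_i$ shows. So only $\Oh(s^2)$ values of $k$ kill one of them, and we can choose $0\le k_i\le\Oh(s^2)$. In the end all entries are this small, and we compute the powers by repeated squaring.
\end{proof}

\subsection{The existential theory}
\begin{theorem}\label{thm:main}
Let $G$ be a finitely generated free, torsion-free hyperbolic or toral relatively hyperbolic group. There is a polynomial $p$ such that every satisfiable Boolean formula $\Phi$ of equations over $G$ of size $n$ has a solution whose values are computed by an SLP of size at most $p(n)$. In particular, these values have length at most $2^{p(n)}$.
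\end{theorem}
\begin{proof}
Let $\sigma$ be a solution, and let $\cS$ be the system of those equations of $\Phi$ which hold under $\sigma$. If $G$ is abelian, replace each remaining equation by a strict inequality in one coordinate which $\sigma$ satisfies. The resulting integer program has a solution of polynomial binary size \cite{Sch}.

Otherwise Proposition~\ref{prop:dominate} gives an ESLP of size $\poly(n)$ for a solution $\sigma'$ of $\cS$ which dominates $\sigma$. If an equation $w=1$ of $\Phi$ fails under $\sigma$, then $\sigma'(w)\ne1$. Append instructions for these elements $\sigma'(w)$ and apply Proposition~\ref{prop:special}. Under $\rho\sigma'$ every equation of $\Phi$ has the same truth value as under $\sigma$.
\end{proof}

\begin{corollary}\label{cor:np}
For every nontrivial group $G$ as in Theorem~\ref{thm:main}, the existential theory of $G$ with constants is NP-complete. If $G$ is a non-cyclic free or torsion-free hyperbolic group, then solvability of systems of equations over $G$ is NP-complete as well.
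\end{corollary}
\begin{proof}
Guess the SLP and evaluate all equations of the formula. This takes polynomial time, because the compressed word problem is in P for free groups \cite{Loh}, for hyperbolic groups \cite{HLS}, and for groups which are hyperbolic relative to free abelian subgroups \cite{HR}. Propositional satisfiability reduces to the existential theory by using the atoms $X=1$. Systems of equations are NP-hard by \cite{KLMT,KMTV}.
\end{proof}

\begin{remark}\label{rem:open}
The system $X_0=a$, $X_{i+1}=X_i^2$ shows that exponential length cannot be avoided. We have not tried to optimize the degree of $p$. Arbitrary rational constraints cannot be added to Corollary~\ref{cor:np} unless NP${}={}$PSPACE \cite{DGH}.

Our proof does not cover free semigroups or hyperbolic groups with torsion. Proposition~\ref{prop:euler} does apply to word equations over free semigroups. But the folds of Section~\ref{sec:graph} and the homeomorphisms of Section~\ref{sec:quad} introduce inverses, so the new solution need not consist of positive words.
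\end{remark}

\end{document}
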